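\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\numberwithin{lemma}{section}
\numberwithin{claim}{section}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}

\begin{document}

\title{Asymptotic stability and global smoothing estimates\\ for all solitons of the gKdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $\partial_t u+\partial_x(\partial_x^2u+f(u))=0$ for an arbitrary $f\in C^1$ with $f(0)=f'(0)=0$. Let $Q$ be any soliton of positive speed: stable, unstable or degenerate. We prove that a solution which is bounded in $H^1$, and which stays close in $L^\infty$ to the translates of $Q$, converges locally to the family of solitons. Martel and Merle obtained this for $C^3$ nonlinearities which are focusing at the origin, speeds $c<c_*(f)$, and solutions close to $Q$ in $H^1$.

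If $f'$ is H\"older continuous near $0$, we prove that the error satisfies the sharp Kato smoothing estimate, globally in time. This answers a question of the same authors. If moreover $\frac d{dc}\int Q_c^2\neq0$, we obtain a rate of convergence in terms of the tail of the initial data. The proofs rest on a virial identity whose dissipation is a sum of two squares for every soliton.
\end{abstract}

\section{Introduction}

This paper concerns the generalized Korteweg--de Vries (gKdV) equations
\begin{equation}\label{kdv}
\partial_t u+\partial_x(\partial_x^2u+f(u))=0,\qquad (t,x)\in I\times\R,
\end{equation}
where $I$ is an interval and
\begin{equation}\label{hypf}
f\in C^1(\R),\qquad f(0)=f'(0)=0 .
\end{equation}
The two equalities can always be arranged by subtracting a constant from $f$ and changing frame. We set $F(s)=\int_0^sf$ and $P(s)=sf(s)-F(s)$.

By a \emph{solution} we mean a function $u\in L^\infty(I,H^1(\R))$ satisfying \eqref{kdv} in the sense of distributions. Since $u_t\in L^\infty(I,H^{-2})$, a solution is H\"older continuous in time with values in $L^2\cap L^\infty$, weakly continuous in $H^1$, and $C^1$ in $H^{-3}$. Uniqueness is never used. For $I=[0,+\infty)$, we call a solution \emph{admissible} if, for every $T>0$,
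\begin{equation}\label{adm}
\int_0^T\!\!\int_n^{n+1}u_{xx}^2\,dxdt\quad\text{is finite for all $n\in\mathbb Z$ and tends to $0$ as $n\to+\infty$.}
\end{equation}
Limits of regular solutions are admissible (see the end of Section A.1). This includes the $H^1$ solutions of Kenig, Ponce and Vega \cite{KPV}.

A \emph{soliton} of speed $c_0>0$ is a nonzero solution of
\begin{equation}\label{ell}
Q_{c_0}''+f(Q_{c_0})=c_0Q_{c_0},\qquad Q_{c_0}\in H^1(\R).
\end{equation}
It generates the traveling wave $Q_{c_0}(x-c_0t)$. After a translation, $Q_{c_0}$ is even and lies on a $C^1$ curve $c\mapsto Q_c$ of even solitons, defined for $c$ near $c_0$ (Section 2). We study the solutions such that
\begin{equation}\label{tube}
\forall t\in I,\qquad \inf_{r\in\R}\|u(t,\cdot+r)-Q_{c_0}\|_{L^\infty}\le\alpha .
\end{equation}
For small $\alpha$, Lemma \ref{mod} attaches to such a solution two $C^1$ functions $c(t)$, $\rho(t)$, with $c(t)=c_0+O(\alpha)$, and an error
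\begin{equation}\label{defeta}
\eta(t,x)=u(t,x+\rho(t))-Q_{c(t)}(x).
\end{equation}
Finally, let
$$b(\alpha)=\sup_{0<|s|\le\alpha}\frac{2P(s)}{s^2}.$$
This function is continuous and nonnegative, and $b(\alpha)\to0$ as $\alpha\to0$.

Our first result holds for every $f$ and every soliton.

\begin{theorem}[Asymptotic stability]\label{TH1}
Assume \eqref{hypf} and let $Q_{c_0}$ be a soliton. There is $\alpha_0>0$ such that every solution on $I=[0,+\infty)$ satisfying \eqref{tube} with $0<\alpha\le\alpha_0$ has the following properties as $t\to+\infty$.
\begin{enumerate}
\item Convergence to the family of solitons. For every $\beta>b(\alpha)$,
\begin{equation}\label{conv}
u(t)-Q_{c(t)}(\cdot-\rho(t))\to0\quad\text{in }(L^2\cap L^\infty)(x>\beta t).
\end{equation}
If $u$ is admissible, the convergence holds in $H^1(x>\beta t)$.
\item Behavior of the parameters. We have $c'(t)\to0$ and $\rho'(t)-c(t)\to0$, and $\int Q_{c(t)}^2$ converges. If $c\mapsto\int Q_c^2$ is nonconstant on each nontrivial subinterval of some neighborhood of $c_0$, then $c(t)$ has a limit $c_+$.
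\end{enumerate}
\end{theorem}

The second result makes the convergence quantitative. It requires that
\begin{equation}\label{hol}
\text{$f'$ is H\"older continuous, of some exponent $\theta\in(0,1]$, near $0$.}
\end{equation}
This holds for all $f\in C^2$, and for $|u|^p$ and $|u|^{p-1}u$ with $p>1$.

\begin{theorem}[Smoothing estimate and rate of convergence]\label{TH2}
Assume \eqref{hypf}, \eqref{hol} and let $Q_{c_0}$ be a soliton. There are $\alpha_0,K,\gamma>0$, depending only on $f$ and $Q_{c_0}$, such that the following holds for every solution satisfying \eqref{tube} with $\alpha\le\alpha_0$.
\begin{enumerate}
\item Global smoothing estimate. Whatever the interval $I$,
\begin{equation}\label{smooth}
\sup_{y\in\R}\int_I\int_y^{y+1}(\eta_x^2+\eta^2)\,dxdt+\int_I\big(|c'|^2+|\rho'-c|^2\big)dt\le K\sup_{t\in I}\int\eta^2(t).
\end{equation}
\item Rate of convergence. Suppose that $I=[0,+\infty)$ and
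\begin{equation}\label{nd}
\frac d{dc}\int Q_c^2\,\Big|_{c=c_0}\neq0 .
\end{equation}
Then, for all $t\ge0$,
\begin{equation}\label{rate}
\begin{split}
&\int\eta^2(t)\min(1,e^{\sqrt{c_0}x})\,dx+\int_t^{\infty}\!\!\int(\eta_x^2+\eta^2)e^{-\sqrt{c_0}|x|}\,dxdt'\\
&\qquad\le Ke^{-\gamma t}\int\eta^2(0)+K\int_{x>\gamma t}\eta^2(0).
\end{split}
\end{equation}
\item Convergence of the position. If, in addition to the assumptions of part 2, $f\in C^2$ and $\int_{x>0}x^su^2(0,x)dx<\infty$ for some $s>1$, then $\rho(t)-c_+t$ has a finite limit.
\end{enumerate}
\end{theorem}

Theorem \ref{TH1} is deduced from the following rigidity statement.

\begin{theorem}[Nonlinear Liouville property]\label{TH3}
Assume \eqref{hypf} and let $Q_{c_0}$ be a soliton. There is $\alpha_0>0$ with the following property. Let $u$ be a solution on $\R$ such that, for some function $r(t)$,
\begin{equation}\label{tight}
\sup_{t\in\R}\|u(t,\cdot+r(t))-Q_{c_0}\|_{L^\infty}\le\alpha_0,\qquad
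\lim_{R\to\infty}\sup_{t\in\R}\int_{|x-r(t)|>R}u^2(t,x)dx=0 .
\end{equation}
Then $u(t,x)=Q_{c_1}(x-x_1-c_1t)$ for some $c_1$ close to $c_0$ and some $x_1\in\R$.
\end{theorem}

Asymptotic stability for \eqref{kdv} goes back to Pego and Weinstein \cite{PW}, in exponentially weighted spaces. Mizumachi \cite{Mizu} treated polynomial weights. Both works concern stable solitons and assume that the linearized operator has no nonzero eigenvalue. In the energy space, Martel and Merle treated the powers $u^2,\dots,u^5$ in \cite{MM00,MM01,MM05}, and Martel \cite{Ma06} proved the linear Liouville property for all powers by means of a dual problem.

The closest earlier work is \cite{MM08}. There, Martel and Merle prove the conclusions of Theorem \ref{TH1} (with $\beta=c_0/10$) and of Theorem \ref{TH3} under three further assumptions:
\begin{itemize}
\item $f$ is $C^3$ ($C^2$ if $p\geq3$), and $f(u)=au^p+o(u^p)$ with $a>0$ and $p\ge2$ an integer;
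\item $Q_{c_0}>0$ and $c_0<c_*(f)$, where $(0,c_*(f))$ is the largest interval of this form on which positive solitons exist;
\item $u(t)$ stays close to the translates of $Q_{c_0}$ in $H^1$.
\end{itemize}
We remove the first two and weaken the third to \eqref{tube}. In particular, the radiation may carry arbitrarily large mass and energy.

A bound on the time integral of the local norm of $\eta$ was proved in \cite{MM05} for $u^2$, $u^3$, $u^4$. For general $f$ it is stated as an open question in \cite{MMref}. Cuccagna and Maeda \cite{CM} obtained such a bound for the subcritical powers $1<p<5$, without relying on well-posedness, and excluded embedded eigenvalues for these powers. Estimate \eqref{smooth} answers the question of \cite{MMref} for every soliton, including the critical and supercritical ones. Part 3 of Theorem \ref{TH2} was proved in \cite{MMref} for $u^2$, $u^3$, $u^4$ and $s=2$.

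We keep several ideas from these papers. They are the monotonicity formulas, which originate in Kato \cite{Kato}, the reduction to a linear Liouville property \cite{MM00,MM01}, the dual problem \cite{Ma06,MM08}, and the weighted space of \cite{PW}. As in \cite{CM}, the proof of \eqref{smooth} combines an estimate far from the soliton with a separate local estimate.

The two main additions are as follows. The virial weight $-Q_c'/Q_c$ of \cite{MM08} has positive derivative exactly where $Q_cf(Q_c)>2F(Q_c)$, which is the reason for the condition $c_0<c_*(f)$. We use a second order functional which needs only the sign of $Q_c'$ (Lemma \ref{vir}). We then turn the linear Liouville property into an inequality for the nonlinear flow which is local in space and time (Lemma \ref{obs}). This inequality is insensitive to unstable eigenvalues and to the vanishing of $\frac d{dc}\int Q_c^2$, and it gives both Theorem \ref{TH2} and Theorem \ref{TH3}.

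\medskip

\noindent\emph{Remark 1.}\quad A positive soliton of speed $c$ exists if and only if $2F(s)/s^2=c$ has a smallest positive root and this root is simple \cite{BL}. For $f(u)=u^2(1-u)^2$, we have $c_*(f)<\infty$, and there is a soliton for every $c>c_*(f)$. For $f(u)=-u^p+u^q$ with integers $2\le p<q$, there is a positive soliton for every $c>0$. None of these solitons is covered by \cite{MM08}.

\medskip

\noindent\emph{Remark 2.}\quad Estimate \eqref{smooth} is as strong as the corresponding estimate for the free flow. Indeed, by Plancherel's theorem, solutions of $\eta_t+\eta_{xxx}-c_0\eta_x=0$ satisfy $\int_\R(3\eta_x^2+c_0\eta^2)(t,y)dt=\int\eta^2(0)$ for every $y$.

The threshold $b(\alpha)$ has the right order. For $f(u)=u^p$, $2\le p\le5$, we have $b(\alpha)=\frac{2p}{p+1}\alpha^{p-1}$, while a soliton of height $\alpha$ has speed $b(\alpha)/p$. The two-soliton solutions of \cite{Ma05} thus show that \eqref{conv} can fail when $\beta<b(\alpha)/p$. If $f'\le0$ near $0$, then $b(\alpha)=0$ for small $\alpha$, and every $\beta>0$ is allowed.

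\medskip

\noindent\emph{Remark 3.}\quad Under \eqref{hol}, the linearized operator never has a nonzero imaginary eigenvalue (Lemma \ref{emb}). For one-dimensional Schr\"odinger equations, the absence of embedded eigenvalues was proved by Collot, Germain and Pacherie \cite{CGP}. Their argument is different, but it also relies on the monotonicity of the soliton on each half-line.

\medskip

\noindent\emph{Remark 4.}\quad We do not treat the stationary waves ($c_0=0$) which exist for some $f$, nor the behavior of $u$ for $x<\beta t$. The condition for the convergence of $c(t)$ is the same as in \cite{MM08}, where convergence is not expected for $f(u)=u^5$.

\medskip

Section 2 collects facts on solitons and modulation. Section 3 contains the virial identity and the proof of Theorem \ref{TH3}. Theorems \ref{TH1} and \ref{TH2} are proved in Section 4, and Section 5 extends Theorem \ref{TH1} to sums of solitons. The monotonicity estimates are in Appendix A, which depends only on Section 2.

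\section{Preliminary results}

\subsection{Stationary equation}

\begin{claim}\label{prof}
A soliton $Q=Q_{c_0}$ is $C^3$ and does not vanish. If $Q>0$, then after a translation $Q$ is even, $Q'<0$ on $(0,\infty)$ and $Q''(0)<0$. Moreover, $Q'/Q$ and $Q''/Q'$ tend to $-\sqrt{c_0}$ at $+\infty$.
\end{claim}

\noindent\emph{Proof.} By \eqref{ell}, $Q\in H^2\cap C^3$ and $(Q')^2=c_0Q^2-2F(Q)$. Hence $Q'$ vanishes at any zero of $Q$, and ODE uniqueness shows that $Q$ has no zero. Uniqueness also shows that $Q$ is symmetric about each critical point. Since $Q$ is not periodic, it has exactly one critical point, which we place at $0$. If $Q''(0)$ were zero, $Q$ would be constant. The limits follow from $(Q'/Q)^2\to c_0$ and $Q''/Q\to c_0$.\hfill$\Box$

\medskip

We may replace $(u,f)$ by $(-u,-f(-\,\cdot))$, or by $(u(c_0^{-3/2}t,c_0^{-1/2}x),f/c_0)$. Therefore, except in Section 5 and in Lemma \ref{monu}, we assume that
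$$c_0=1,\qquad Q=Q_1>0 .$$

\subsection{Linearized operator around $Q$}

Let $\LL=-\partial_x^2+1-f'(Q)$, so that $\LL Q'=0$. We write $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing, and we set
$$X^j=\{w:\cosh(3x/4)\,w\in H^j\}\ \subset\ X_+^j=\{w:e^{3x/4}w\in H^j\}.$$
By Claim \ref{prof}, $Q\in X^3$ and $1/Q\le Ke^{3|x|/2}$.

\begin{claim}\label{lin}
The kernel of $\LL$ in $X_+^1$ is spanned by $Q'$. There is a $C^1$ curve $c\mapsto Q_c\in X^2$ of even solitons, defined near $c=1$, with $Q_1=Q$. The function $S_c=\partial_cQ_c$ satisfies
$$(-\partial_x^2+c-f'(Q_c))S_c=-Q_c .$$
\end{claim}

\noindent\emph{Proof.} If $w\in X_+^1$ and $\LL w=0$, the Wronskian of $w$ and $Q'$ is constant and integrable, hence zero.

The operator $1-\partial_x^2:X^2\to X^0$ is invertible, its inverse being the convolution with $\frac12e^{-|x|}$. Multiplication by $f'(Q)$ is compact from $X^2$ to $X^0$. On even functions $\LL$ is injective, and therefore invertible. Since $X^2\subset L^\infty$ and $f(0)=0$, the map $(c,w)\mapsto-w''+cw-f(w)$ is $C^1$ from $\R\times X^2$ to $X^0$. We conclude by the implicit function theorem.\hfill$\Box$

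\medskip

In particular, $|Q_c|+|Q_c'|+|S_c|\le Ke^{-3|x|/4}$ for $c$ near $1$. We write $S=S_1$. Condition \eqref{nd} means that $\langle S,Q\rangle\ne0$.

\subsection{Decomposition of a solution close to $Q$}

Since $\LL S=-Q$, the even function $S$ does not vanish identically on $(-1,1)$. Fix $Z_1,Z_2\in C_c^\infty(-1,1)$, with $Z_1$ odd and $Z_2$ even, such that $\langle Q',Z_1\rangle=\langle S,Z_2\rangle=1$.

\begin{lemma}[Modulation]\label{mod}
There are $\alpha_0,K>0$ such that, for any solution satisfying \eqref{tube} with $\alpha\le\alpha_0$, there exist $c,\rho\in C^1(I)$ for which the function \eqref{defeta} satisfies
\begin{equation}\label{orth}
\langle\eta(t),Z_1\rangle=\langle\eta(t),Z_2\rangle=0,\qquad |c(t)-1|+\|\eta(t)\|_{L^\infty}\le K\alpha .
\end{equation}
Moreover, with $\ell_1=\rho'-c$, $\ell_2=-c'$ and $W=\rho'-\int_0^1f'(Q_c+s\eta)ds$,
\begin{gather}
\eta_t=(-\eta_{xx}+W\eta)_x+\ell_1Q_c'+\ell_2S_c,\label{eqeta}\\
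|\ell_1|+|\ell_2|\le K\|\eta\|_{L^2(-1,1)}.\label{par}
\end{gather}
\end{lemma}

\noindent\emph{Proof.} The map
$$(w,r,c)\mapsto\big(\langle w,Z_i(\cdot-r)\rangle-\langle Q_c,Z_i\rangle\big)_{i=1,2}$$
is $C^1$ near $(Q,0,1)$ in $H^{-3}(-2,2)\times\R^2$. Its Jacobian in $(r,c)$ at this point is ${\rm diag}(1,-1)$. Thus, when $\|w-Q\|_{L^\infty(-2,2)}$ is small, it has a unique zero $(r,c)$ in a fixed neighborhood of $(0,1)$, and $|r|+|c-1|\le K\|w-Q\|_{L^\infty(-2,2)}$. We apply this to the translate of $u(t)$ given by \eqref{tube}.

Two translates of $Q$ at distance at most $3\alpha$ in $L^\infty$ have centers at distance $O(\alpha)$. By uniqueness, the resulting $(\rho(t),c(t))$ does not depend on the chosen translate, and the same translation can be used at nearby times. Since $u\in C^1(I,H^{-3})$, the functions $c$ and $\rho$ are $C^1$.

Equation \eqref{eqeta} follows from \eqref{kdv} and \eqref{ell}. Pairing it with $Z_1$ and $Z_2$ gives $|\ell_1|+|\ell_2|\le K(1+|\ell_1|)\|\eta\|_{L^2(-1,1)}$, which implies \eqref{par}.\hfill$\Box$

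\medskip

The function $u(-t,-x)$ is also a solution. By parity, its decomposition is given by $c(-t)$, $-\rho(-t)$ and $\eta(-t,-x)$. We refer to this symmetry as \emph{reflection}.

\section{Rigidity results}

\subsection{Linear Liouville property}

For the proof of Theorem \ref{TH2}, it is important to allow some growth in time.

\begin{proposition}[Linear Liouville property]\label{liou}
Let $\eta(t,x)$, $\ell_1(t)$, $\ell_2(t)$ satisfy, in the sense of distributions for $(t,x)\in\R^2$,
\begin{equation}\label{eqlin}
\eta_t=(\LL\eta)_x+\ell_1Q'+\ell_2S,\qquad\langle\eta,Z_1\rangle=\langle\eta,Z_2\rangle=0,
\end{equation}
and assume that
\begin{equation}\label{temp}
\int_\R\big(\|\eta(t)\|_X^2+\ell_1^2(t)+\ell_2^2(t)\big)\frac{dt}{1+t^2}<\infty .
\end{equation}
Then $\eta=0$ in each of the following cases:
\begin{itemize}
\item[\rm(i)] $X=X^1$;
\item[\rm(ii)] $X=X_+^1$, and \eqref{hol} and \eqref{nd} hold.
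\end{itemize}
\end{proposition}

Following \cite{Ma06,MM08}, we work with the dual equation $w_t=\LL w_x$. Define
$$\phi=-Q',\qquad h=Q(0)-Q,\qquad k(x)=\frac12\int_0^x\frac{h^2}{\phi^2},\qquad g(x)=\int_0^xk\phi .$$
The functions $\phi$, $k$, $g$ are odd and positive for $x>0$. The function $h$ is even, positive for $x\neq0$, and $h'=\phi$. Write $a\approx a'$ if $a/a'$ lies between two positive constants. Claim \ref{prof} and l'H\^opital's rule give
\begin{equation}\label{asy}
\begin{aligned}
&\phi\approx x,&&h\approx x^2,&&k\approx x^3,&&g\approx x^5&&\text{on }(0,1],\\
&\phi\approx Q,&&h\approx1,&&k\approx Q^{-2},&&g\approx Q^{-1}&&\text{on }[1,\infty).
\end{aligned}
\end{equation}
For $w\in X^3$, set $z=w_x/\phi$ (for $x\neq0$) and $\zeta=\phi w_{xx}-\phi'w_x$. Since $\LL\phi=0$,
\begin{equation}\label{sys}
w_x=\phi z,\qquad z_x=\phi^{-2}\zeta,\qquad\zeta_x=-\phi\,\LL w_x .
\end{equation}
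We introduce the quadratic forms
$$\V(w)=\int\Big(\phi w^2+\frac{h^2}{2\phi}w_x^2+\frac g{\phi^2}\zeta^2\Big),\qquad
\D(w)=\int\Big(\frac h{\phi^2}\zeta^2+\frac32k\phi\,(\LL w_x)^2\Big).$$
We have $|\zeta|\le KQ(|w_x|+|w_{xx}|)$. By \eqref{asy}, both integrands are bounded by $KQ^{-1}\sum_{j\le3}(\partial_x^jw)^2$, so that $\V$ and $\D$ are continuous on $X^3$. Note that $\D\ge0$.

\begin{lemma}[Virial identity]\label{vir}
If $w\in C^1(\R,X^3)$ and $w_t=\LL w_x$, then
$$\frac d{dt}\V(w)=-2\D(w).$$
\end{lemma}

\noindent\emph{Proof.} For $x\ne0$, we use \eqref{sys}, where now $\zeta_x=-\phi w_t$, together with $w_{tx}=\phi z_t$ and $z_{tx}=\phi^{-2}\zeta_t$. This gives
\begin{align*}
(w\zeta)_x&=\phi z\zeta-\phi ww_t,\\
(hz\zeta)_x&=\phi z\zeta+h\phi^{-2}\zeta^2-h\phi zw_t,\\
(\tfrac12h^2zw_t)_x&=h\phi zw_t+k'\zeta w_t+\tfrac12h^2\phi zz_t,\\
(k\zeta w_t)_x&=k'\zeta w_t-k\phi w_t^2+k\phi\zeta z_t,\\
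\big(g(\zeta z_t+\tfrac12w_t^2)\big)_x&=k\phi\zeta z_t+\tfrac12k\phi w_t^2+g\phi^{-2}\zeta\zeta_t .
\end{align*}
Hence the function $J=w\zeta-hz\zeta-\frac12h^2zw_t+k\zeta w_t-g(\zeta z_t+\frac12w_t^2)$ satisfies
$$J_x=-\frac12\partial_t\Big(\phi w^2+\frac12h^2\phi z^2+\frac g{\phi^2}\zeta^2\Big)-\frac h{\phi^2}\zeta^2-\frac32k\phi w_t^2 .$$
Near $0$, both $z$ and $z_t$ are $O(1/|x|)$. By \eqref{asy}, $J$ therefore has the same limit $w(t,0)\zeta(t,0)$ on both sides of $0$. For $|x|\ge1$,
$$|J|\le KQ^{-1}(w^2+w_x^2+w_{xx}^2+w_t^2+w_{tx}^2).$$
Thus $J$ and $J_x$ are integrable on $\R$, and $\int J_x=0$.\hfill$\Box$

\begin{lemma}[Coercivity]\label{coer}
Let $w\in X^3$ with $\langle w,Q'\rangle=0$. Then $\V(w)$ and $\D(w)$ do not change when a multiple of $Q$ is added to $w$. Moreover,
$$|\V(w)|\le K\D(w),$$
and $\D(w)=0$ only if $w$ is a multiple of $Q$.
\end{lemma}

\noindent\emph{Proof.} Adding $\lambda Q$ changes neither $\zeta$ nor $\LL w_x$. By parity $\V(Q)=0$, so that
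$$\V(w+\lambda Q)-\V(w)=2\lambda\int\big(\phi Qw-\tfrac12h^2w_x\big)=2\lambda\int(Q+h)\phi w=2\lambda Q(0)\int\phi w=0 .$$

Write $\D=\D(w)$, and fix $A\ge1$ such that $\phi'\le-\frac12\phi$ on $[A,\infty)$. By \eqref{asy} and \eqref{sys},
$$\int_0^A\zeta^2+\int_A^\infty\phi^{-3}\zeta_x^2\le K\D .$$
Let $\lambda_\pm=z(\pm A)$. We have three Hardy inequalities:
\begin{align*}
\int_A^\infty\phi^{-3}\zeta^2&\le K\int_A^\infty\phi^{-3}\zeta_x^2\le K\D,\\
\int_A^\infty\phi(z-\lambda_+)^2&\le K\int_A^\infty\phi z_x^2=K\int_A^\infty\phi^{-3}\zeta^2\le K\D,\\
\int_0^Ax^2(z-\lambda_+)^2&\le K\int_0^Ax^4z_x^2\le K\int_0^A\zeta^2\le K\D .
\end{align*}
To obtain them, use respectively $\phi^{-3}\le\frac23(\phi^{-3})'$, $\phi\le-2\phi'$ and $x^2=\frac13(x^3)'$, integrate by parts, and apply the Cauchy--Schwarz inequality. The left-hand sides are finite because $w\in X^3$, and the boundary terms vanish or have the favorable sign.

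The same estimates hold for $x<0$. It follows that the third term of $\V(w)$ is $O(\D)$, and that
$$\int_{\pm x>0}Q^{-1}(w_x-\lambda_\pm\phi)^2\le K\D .$$
Since $Q\in L^1$, we deduce $0=\int w_x=(\lambda_+-\lambda_-)Q(0)+O(\D^{1/2})$. Therefore $\tilde w=w+\lambda_+Q$ satisfies
$$\|\tilde w\|_{L^\infty}^2\le K\int Q^{-1}\tilde w_x^2\le K\D .$$
As $h^2/|\phi|\le K/Q$, this gives $|\V(w)|=|\V(\tilde w)|\le K\D$. If $\D=0$, then $\tilde w=0$.\hfill$\Box$

\medskip

The next lemma is needed only in case (ii). The flux argument in its proof is due to Pego and Weinstein \cite{PW92,PW}.

\begin{lemma}[No embedded eigenvalue]\label{emb}
Assume \eqref{hol} and let $\tau\in\R\setminus\{0\}$. If a complex valued function $\xi$ in $L^2$ or in $X_+^0$ satisfies $(\LL\xi)'=i\tau\xi$, then $\xi=0$.
\end{lemma}

\noindent\emph{Proof.} Let $w=\LL\xi$. The vector $(w,\xi,\xi')$ solves a first order linear system. Its matrix is constant up to the term $f'(Q)$, which is integrable by \eqref{hol}. The eigenvalues of the constant matrix solve $\mu-\mu^3=i\tau$. They are
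$$i\omega,\qquad-\tfrac i2\omega\pm\big(1+\tfrac34\omega^2\big)^{1/2},\qquad\text{where }\omega\in\R,\quad\omega+\omega^3=\tau .$$
They are simple, so Levinson's theorem \cite[Chapter 3, Theorem 8.1]{CL} provides, at each end of $\R$, a basis of solutions of the form $e^{\mu x}\big((1-\mu^2,1,\mu)+o(1)\big)$. By the assumption on $\xi$, the vector is $O(e^{-x})$ at $+\infty$. At $-\infty$, it equals $a$ times the basis solution with $\mu=i\omega$, plus $O(e^x)$, for some $a\in\mathbb C$.

The quantity $|w|^2+2\,{\rm Re}(i\tau\xi\bar\xi')$ has zero derivative. Its limits are $0$ at $+\infty$ and $|a|^2((1+\omega^2)^2+2\tau\omega)$ at $-\infty$. Since $\tau\omega>0$, we get $a=0$, and so $w\in X^3$.

Now ${\rm Re}(e^{i\tau t}w)$ is a periodic solution of the dual equation. By Lemma \ref{vir}, $\D$ vanishes on it, so that its time derivative is zero. Hence $w=0$ and $\xi=w'/(i\tau)=0$.\hfill$\Box$

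\medskip

\noindent\emph{Proof of Proposition \ref{liou}.} (i) For a Hilbert space $E$, let $\mathcal T(E)$ be the set of smooth $E$-valued functions of $t$ whose derivatives of all orders $j\ge0$ are square integrable for $dt/(1+t^2)$. Convolution in time with a test function preserves \eqref{eqlin}. We may thus assume that $\eta\in\mathcal T(X^1)$ and $\ell_i\in\mathcal T(\R)$.

Let $v=\LL\eta\in\mathcal T(X^{-1})$. By \eqref{eqlin}, $v_x\in\mathcal T(X^1)$, hence $v\in\mathcal T(X^2)$. Applying $\LL$ to \eqref{eqlin}, we find
$$v_t=\LL v_x-\ell_2Q .$$
This shows that $v_{xxx}\in\mathcal T(X^0)$, and so $v\in\mathcal T(X^3)$. We have $\langle v,Q'\rangle=0$, and $w=v+(\int_0^t\ell_2)Q$ solves $w_t=\LL w_x$. By Lemmas \ref{vir} and \ref{coer}, the function $V(t)=\V(v(t))$ satisfies, for some $\lambda>0$,
$$V'=-2\D(v)\le-\lambda|V| .$$
If $V(t_0)<0$, then $|V|$ grows exponentially as $t\to+\infty$. If $V(t_0)>0$, it grows exponentially as $t\to-\infty$. Both are impossible, since $\int|V|\,dt/(1+t^2)<\infty$. Hence $V\equiv0$ and $\D(v)\equiv0$, so that $v(t)$ is a multiple of $Q$. By Claim \ref{lin}, $\eta(t)\in{\rm span}(Q',S)$. The orthogonality conditions give $\eta=0$.

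\smallskip

(ii) For $\tau\in\R$, define $\mathcal A(\tau):X_+^1\times\mathbb C^2\to X_+^{-2}\times\mathbb C^2$ by
$$\mathcal A(\tau)(\xi,a_1,a_2)=\big(i\tau\xi-(\LL\xi)'-a_1Q'-a_2S,\ \langle\xi,Z_1\rangle,\ \langle\xi,Z_2\rangle\big).$$
For $\mu=i\omega-\frac34$ with $\omega$ real, we have ${\rm Re}(\mu^3-\mu)=\frac{21}{64}+\frac94\omega^2>0$. Hence $i\tau+\partial_x^3-\partial_x$ is invertible from $X_+^1$ to $X_+^{-2}$. The other terms are compact, so $\mathcal A(\tau)$ is Fredholm of index zero.

Let $(\xi,a_1,a_2)$ be in its kernel. We claim that $\xi\in{\rm span}(Q',S)$. If $\tau\ne0$, the operator $i\tau-\partial_x\LL$ maps this span onto itself, and the claim follows from Lemma \ref{emb}. If $\tau=0$, pairing the first component with $Q$ gives $a_2\langle S,Q\rangle=0$, so $a_2=0$. Then $\LL\xi=-a_1Q$, and the claim follows from Claim \ref{lin}. By orthogonality $\xi=0$, and then $a_1=a_2=0$.

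Thus $\mathcal A(\tau)$ is invertible for all real $\tau$, and its inverse is smooth in $\tau$. By \eqref{temp}, $(\eta,\ell_1,\ell_2)$ has a Fourier transform in time, which is a vector valued distribution. By \eqref{eqlin}, this distribution is annihilated by $\mathcal A(\tau)$. It is therefore zero.\hfill$\Box$

\subsection{Nonlinear Liouville property -- Proof of Theorem \ref{TH3}}

Let $R_0\ge1$ and $K_0$ be the constants of Lemma \ref{moneta}, and set
\begin{equation}\label{defm}
m(t)=\int_{|x|<R_0}\eta^2(t,x)dx .
\end{equation}

\begin{lemma}[Local estimate]\label{obs}
Let $\varpi(x)=e^{3|x|/2}$. For every $\varepsilon>0$ there is $R>R_0$ such that any solution satisfying \eqref{tube} on $[t_0-R,t_0+R]$, with $\alpha\le1/R$, verifies
$$\int_{t_0}^{t_0+1}m(t)dt\le\varepsilon\int_{t_0-R}^{t_0+R}\int_{|x|<R}(\eta_x^2+\eta^2)\,\varpi\,\frac{dxdt}{1+(t-t_0)^2}.$$
Under \eqref{hol} and \eqref{nd}, the same is true with $\varpi(x)=e^{3x/2}$.
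\end{lemma}

\noindent\emph{Proof.} Suppose that, for each large integer $R=n$, the inequality fails for some solution $u_n$ with $t_0=0$. Its left-hand side is then a positive number $\lambda_n^2$. The function $\xi_n=\eta_n/\lambda_n$ satisfies
$$\int_0^1\!\!\int_{|x|<R_0}\xi_n^2=1,\qquad\int_{-n}^n\int_{|x|<n}\big((\partial_x\xi_n)^2+\xi_n^2\big)\varpi\,\frac{dxdt}{1+t^2}\le\frac1\varepsilon .$$
By \eqref{par}, the functions $\ell_{i,n}/\lambda_n$ are bounded in $L^2((-n,n),dt/(1+t^2))$. By \eqref{orth} and \eqref{par}, $c_n\to1$ and $W_n\to1-f'(Q)$ uniformly. By \eqref{eqeta}, $\partial_t\xi_n$ is locally bounded in $L^2_tH^{-2}_x$.

The Aubin--Lions lemma gives a subsequence along which $\xi_n$ converges in $L^2_{\rm loc}(\R^2)$, and the $\ell_{i,n}/\lambda_n$ converge weakly in $L^2_{\rm loc}(\R)$. The limit of $\xi_n$ is not zero. The limits satisfy \eqref{eqlin} and, by lower semicontinuity, \eqref{temp}. This contradicts Proposition \ref{liou}.\hfill$\Box$

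\medskip

\noindent\emph{Proof of Theorem \ref{TH3}.} Decompose $u$ by Lemma \ref{mod}. Since $|\rho-r|\le K\alpha_0$, the second condition in \eqref{tight} holds with $\rho$ in place of $r$. Take $\alpha_0$ so small that $\frac{15}{16}\le\rho'\le2$ and $b(\alpha_0)<\frac1{32}$.

\smallskip

\emph{Step 1.} Exponential decay (compare \cite{LM}). Let $t_0\in\R$ and $A>0$. We apply Lemma \ref{monu} with $\kappa=1$, $b'=\frac1{32}$ and $y(t)=\rho(t)+A+\frac1{32}(t_0-t)$, for $t\le t_0$. The right-hand side of \eqref{mon1} is $K\exp(-\frac32A-\frac3{64}(t_0-t))$. By \eqref{tight}, $\int u^2(t)\psi(x-y(t))\to0$ as $t\to-\infty$. Integrating over $(-\infty,t_0]$, we find
$$\int u^2(t_0)\psi(x-y(t_0))+\int_{t_0-1}^{t_0}\int(u_x^2+u^2)\psi'(x-y(t))\le Ke^{-3A/2},$$
with $K$ independent of $t_0$ and $A$. Multiply by $e^{3A/2}$ and let $A\to\infty$, using Fatou's lemma. By reflection, and since $Q_c$ is bounded in $X^1$, we obtain
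$$\sup_t\|\eta(t)\|_{X^0}<\infty,\qquad\mathcal N:=\sup_{t_0}\int_{t_0}^{t_0+1}\!\!\int(\eta_x^2+\eta^2)e^{3|x|/2}<\infty .$$

\emph{Step 2.} Conclusion. In this step the constants do not depend on $u$. Let $\bar m=\sup_{t}\int_t^{t+1}m$ and $Y(t)=\int\eta^2(t)e^{3x/2}$. By Lemma \ref{moneta}(i),
$$Y'+\tfrac3{20}\int(\eta_x^2+\eta^2)e^{3x/2}\le K_0m .$$
Since $Y$ is bounded, $Y(t)\le K_0\int_{-\infty}^te^{-3(t-t')/20}m(t')dt'\le K\bar m$. Integrating the same inequality over unit intervals and using reflection, we get $\mathcal N\le K\bar m$.

On the other hand, Lemma \ref{obs} gives $\bar m\le K\varepsilon\mathcal N$. Choosing $\varepsilon$, and then $\alpha_0$, small enough, we conclude that $\mathcal N=0$. Thus $\eta=0$. By \eqref{par}, $c$ is constant and $\rho'=c$.\hfill$\Box$

\section{Asymptotic stability -- Proofs of Theorems \ref{TH1} and \ref{TH2}}

\subsection{Proof of Theorem \ref{TH1}}

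We follow the scheme of \cite{MM01,MM08}. Since Theorem \ref{TH3} applies to distributional solutions, no continuity property of the flow is needed. In this subsection, constants may depend on $u$ and $\beta$, except for those in bounds of the form $K\alpha$.

Take $\alpha_0$ so small that $\frac{15}{16}\le\rho'\le2$ and $b(\alpha_0)<\frac12$. It is enough to consider $\beta\le\frac12$. Fix $b(\alpha)<b'<\sigma<\beta$, and set
$$\kappa=\sqrt{\sigma-b'},\qquad\Psi(x)=\frac{\psi(\kappa x)}{\psi(+\infty)},\qquad\I(t,y)=\int d(t,x)\Psi(x-y)dx .$$
Here $d$ is either $u^2$ or, if $u$ is admissible, the density $u_x^2-2F(u)+\Lambda u^2\ge u_x^2+u^2$ of Lemma \ref{monu}. The function $\I$ is bounded, nonnegative and nonincreasing in $y$. By Lemma \ref{monu}, there is $\delta>0$ such that, for any $C^1$ path with $\sigma\le y'\le2$ and any $t_1\le t_2$,
\begin{equation}\label{path}
\I(t_2,y(t_2))\le\I(t_1,y(t_1))+K\int_{t_1}^{t_2}e^{-\delta|y(t)-\rho(t)|}dt .
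\end{equation}

\emph{Step 1.} Smallness away from the soliton. We claim that
\begin{equation}\label{tail}
\lim_{A\to\infty}\limsup_{t\to+\infty}\int_{x>\beta t,\ |x-\rho(t)|>A}d(t,x)dx=0 .
\end{equation}
First, \eqref{path} with $y=\beta t$ shows that $\I(t,\beta t)$ has a limit $\I_\infty$.

Next, take $y(t)=\rho(t_0)+A-\sigma(t_0-t)$ on $[0,t_0]$. Then $y-\rho\ge A+\frac14(t_0-t)$, and $y(0)\to+\infty$ as $t_0\to+\infty$. Hence
\begin{equation}\label{right}
\limsup_{t_0\to+\infty}\I(t_0,\rho(t_0)+A)\le Ke^{-\delta A}.
\end{equation}
Finally, take $y(t)=\rho(t_0)-A+\sigma(t-t_0)$ for $t\ge t_0$. Then $\rho-y\ge A+\frac14(t-t_0)$, and $y(t)\le\beta t$ for large $t$. Hence $\I_\infty\le\I(t_0,\rho(t_0)-A)+Ke^{-\delta A}$, which gives
$$\limsup_{t\to+\infty}\int d(t,x)\big[\Psi(x-\beta t)-\Psi(x-\rho(t)+A)\big]dx\le Ke^{-\delta A}.$$
The bracket is nonnegative for large $t$. For large $A$, it is at least $\frac12\Psi(0)$ on $\beta t<x<\rho(t)-2A$. Together with \eqref{right}, this proves \eqref{tail}.

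\smallskip

\emph{Step 2.} Convergence in $L^2\cap L^\infty$. Let $t_n\to+\infty$. The functions $u(t_n+t,x+\rho(t_n))$, $\rho(t_n+t)-\rho(t_n)$ and $c(t_n+t)$ are locally bounded and equicontinuous. Along a subsequence, they converge locally uniformly to some $\tilde u$, $\tilde\rho$ and $\tilde c$.

The function $\tilde u$ is a solution on $\R$, and $\|\tilde u(t,\cdot+\tilde\rho(t))-Q\|_{L^\infty}\le K\alpha$ by \eqref{orth}. Since $\rho(t)-\beta t\to+\infty$, \eqref{tail} and Fatou's lemma give the second condition in \eqref{tight}. By Theorem \ref{TH3}, $\tilde u(0)=Q_{c_1}(\cdot-x_1)$, with $|c_1-1|+|x_1|\le K\alpha$. The orthogonality conditions pass to the limit, so the uniqueness of the decomposition gives $x_1=0$ and $c_1=\tilde c(0)$. Thus $\eta(t_n)\to0$ locally uniformly along the subsequence.

The sequence $(t_n)$ was arbitrary. Hence $\eta(t)\to0$ locally uniformly, and weakly in $H^1$, as $t\to+\infty$. With \eqref{tail}, this gives \eqref{conv} in $L^2$. The $H^1$ bound then gives it in $L^\infty$. By \eqref{par}, $c'\to0$ and $\rho'-c\to0$.

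Take $d=u^2$ and use \eqref{conv} for a slightly smaller $\beta$. We obtain $\int Q_{c(t)}^2\to\I_\infty$. The limit points of the continuous function $c(t)$ form an interval, on which $\int Q_c^2=\I_\infty$. This proves part 2.

\smallskip

\emph{Step 3.} Convergence in $H^1$. Let $u$ be admissible, and take $d=u_x^2-2F(u)+\Lambda u^2$. Set
$$\Gamma(t)=\int\eta_x^2(t,x)\Psi(x+\rho(t)-\beta t)dx,\qquad\mathcal E(c)=\int\big((Q_c')^2-2F(Q_c)+\Lambda Q_c^2\big).$$
Lemma \ref{monu} with $y=\rho$ shows that, for each $A$, $\int_t^{t+1}\int_{|x|<A}\eta_{xx}^2$ is bounded uniformly in $t$. By Step 2 and interpolation, $\int_t^{t+1}\int_{|x|<A}\eta_x^2\to0$. Using \eqref{tail} for a slightly smaller $\beta$, we deduce
$$\int_t^{t+1}\Gamma(t')dt'\to0 .$$
On the other hand, Step 2 for a slightly smaller $\beta$ and the weak convergence $\eta_x(t)\rightharpoonup0$ give
$$\I(t,\beta t)=\mathcal E(c(t))+\Gamma(t)+o(1).$$
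The left-hand side converges, $\mathcal E$ is continuous, and $c'\to0$. Therefore the oscillation of $\Gamma$ on $[t,t+1]$ tends to $0$. It follows that $\Gamma(t)\to0$.\hfill$\Box$

\subsection{Proof of Theorem \ref{TH2}}

Fix $\varepsilon=1/(40\pi K_0)$, let $R$ be given by Lemma \ref{obs}, and take $\alpha_0\le1/R$. Let $[t_1,t_2]\subset I$ have length at least $2R+1$. Integrating the inequality of Lemma \ref{obs} over $t_0\in[t_1+R,t_2-R]$, we get
\begin{equation}\label{sum}
\int_{t_1}^{t_2}m\le\int_{t_1}^{t_1+R+1}m+\int_{t_2-R}^{t_2}m+\pi\varepsilon\int_{t_1}^{t_2}\!\!\int_{|x|<R}(\eta_x^2+\eta^2)\varpi .
\end{equation}
Lemma \ref{moneta}(ii), with $\kappa=1$ and $y=R$, gives
\begin{equation}\label{ext}
\int_{t_1}^{t_2}\!\!\int_{|x|<R}(\eta_x^2+\eta^2)e^{3x/2}\le10\,e^{3R/2}\int\eta^2(t_1)\psi+10K_0\int_{t_1}^{t_2}m .
\end{equation}
The point is that the last constant does not depend on $R$.

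\smallskip

\emph{Step 1.} Proof of \eqref{smooth}. Let $m_*=\sup_I\int\eta^2$. By reflection, \eqref{ext} also holds with $e^{-3x/2}$ on the left and $\int\eta^2(t_2,x)\psi(-x)dx$ on the right. We insert both bounds in \eqref{sum}, with $\varpi=e^{3|x|/2}$, and obtain
$$\int_{t_1}^{t_2}m\le Km_*+\frac12\int_{t_1}^{t_2}m .$$
Thus $\int_Im\le Km_*$; for short intervals this is obvious. By \eqref{par}, the second term in \eqref{smooth} is controlled.

Now apply Lemma \ref{moneta}(ii) with $\kappa=1$ and any $y\ge0$, and divide by $e^{3y/2}$:
$$\int_I\int(\eta_x^2+\eta^2)\psi'(x-y)\le Km_*+K\int_Im\le Km_* .$$
Reflection gives the bound for $y\le0$. This proves \eqref{smooth}.

\smallskip

\emph{Step 2.} Proof of \eqref{rate}. For $t,y\ge0$, set
$$Y(t,y)=\int\eta^2(t)\,\psi\big(\tfrac{x-y}2\big)dx,\qquad M(t)=\int_t^\infty m,\qquad B(t)=\int_0^te^{-\frac3{40}(t-t')}m(t')dt' .$$
By Step 1, $M$ is finite. Lemma \ref{moneta}(ii) with $\kappa=\frac12$ reads
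\begin{equation}\label{half}
\partial_tY+\frac1{20}\int(\eta_x^2+\eta^2)\psi'\big(\tfrac{x-y}2\big)dx\le K_0e^{-3y/4}m .
\end{equation}
In particular, $\partial_tY-\frac1{10}\partial_yY\le K_0e^{-3y/4}m$. Integration along characteristics gives
\begin{equation}\label{char}
Y(t,y)\le Y\big(0,y+\tfrac t{10}\big)+K_0e^{-3y/4}B(t).
\end{equation}

Under \eqref{nd}, we may use \eqref{sum} with $\varpi=e^{3x/2}$. Combine it with \eqref{ext}, take $t_1=t$ and let $t_2\to+\infty$. Since $\psi(x)\le K\psi(x/2)$, we obtain
$$M(t)\le2\int_t^{t+R+1}m+KY(t,0).$$
We have $m\le KY(\cdot,0)$, so \eqref{half} and Gronwall's lemma give $\int_t^{t+R+1}m\le KY(t,0)$. By \eqref{char},
$$M(t)\le KY(t,0)\le KY\big(0,\tfrac t{10}\big)+KB(t).$$
Consequently, for some $\gamma>0$,
$$(M+B)'=-\tfrac3{40}B\le-2\gamma(M+B)+KY\big(0,\tfrac t{10}\big),\qquad(M+B)(0)\le K\int\eta^2(0).$$
We integrate this inequality and split the integral at $t/2$. Since $Y(0,\cdot)$ is nonincreasing,
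$$M(t)+B(t)\le Ke^{-\gamma t}\int\eta^2(0)+KY\big(0,\tfrac t{20}\big).$$
Moreover, $Y(0,\frac t{20})\le Ke^{-3t/160}\int\eta^2(0)+K\int_{x>t/40}\eta^2(0)$. We decrease $\gamma$, and use \eqref{char} and \eqref{half} at $y=0$. This yields
\begin{equation}\label{rate2}
Y(t,0)+B(t)+\int_t^\infty\!\!\int(\eta_x^2+\eta^2)e^{-3|x|/4}\le Ke^{-\gamma t}\int\eta^2(0)+K\int_{x>\gamma t}\eta^2(0),
\end{equation}
which implies \eqref{rate}.

\smallskip

\emph{Step 3.} Convergence of the position. Constants now depend on $u$. By Theorem \ref{TH1} and \eqref{nd}, $c(t)\to c_+$. Write $Q_+=Q_{c_+}$, $S_+=S_{c_+}$ and $q(t)=\int\eta^2(t)e^{-3|x|/4}$. By \eqref{rate2} and \eqref{char}, for $t\ge1$ and $y\ge0$,
$$q(t)+\int_t^\infty q\le Kt^{-s},\qquad\int_{x>y}\eta^2(t)\le K(t+y)^{-s}.$$
Applying the Cauchy--Schwarz inequality on the intervals $2^jt\le x+t\le2^{j+1}t$, we get
\begin{equation}\label{L1}
\int_{x>0}|\eta(t)|\le Kt^{(1-s)/2}.
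\end{equation}
Since $f\in C^2$, the function $N=f(Q_c+\eta)-f(Q_c)-f'(Q_c)\eta$ is $O(\eta^2)$. By \eqref{eqeta} and \eqref{par},
$$\frac d{dt}\Big(\frac12\int Q_c^2+\langle\eta,Q_c\rangle\Big)=\langle N,Q_c'\rangle-\ell_1\langle\eta,Q_c'\rangle-\ell_2\langle\eta,S_c\rangle=O(q).$$
Hence $\frac12\int Q_c^2-\frac12\int Q_+^2+\langle\eta,Q_c\rangle=O(t^{-s})$. Let $w=\eta+Q_c-Q_+$. Using \eqref{nd} and \eqref{par}, we deduce successively
$$|c-c_+|+|\rho'-c_+|\le K(q^{1/2}+t^{-s}),\qquad|\langle w,Q_+\rangle|\le K(q+t^{-s}).$$
The function $w$ solves
$$w_t=\big(-w_{xx}+c_+w-f'(Q_+)w+O(w^2)\big)_x+(\rho'-c_+)(Q_++w)_x .$$
We pair this equation with $\Theta(x)=\int_{-\infty}^xS_+$, which is bounded and is $O(e^{3x/4})$ at $-\infty$. This is justified by \eqref{L1}, after truncating $\Theta$ at $+\infty$. By Claim \ref{lin},
$$\frac d{dt}\langle w,\Theta\rangle+(\rho'-c_+)\langle Q_+,S_+\rangle=\langle w,Q_+\rangle+O(q+t^{-2s})=O(q+t^{-s}).$$
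The right-hand side is integrable on $[1,\infty)$. Also $\langle w,\Theta\rangle\to0$, by \eqref{L1}, $q\to0$ and $c\to c_+$. Since $\langle Q_+,S_+\rangle\ne0$, the function $\rho(t)-c_+t$ converges.\hfill$\Box$

\section{Multi-soliton case}

The next result extends \cite[Theorem 3]{MM08} and the asymptotic stability result of \cite{MMT} to arbitrary solitons, of either sign, with distinct speeds.

\begin{theorem}[Asymptotic stability of sums of solitons]\label{TH4}
Assume \eqref{hypf}. Let $Q^1,\dots,Q^N$ be even solitons with speeds $c_1^0>\dots>c_N^0>0$, and let $Q_c^j$ be the corresponding curves. There are $\alpha_0,L_0>0$ with the following property. Let $0<\alpha\le\alpha_0$, and let $u$ be a solution on $[0,+\infty)$. Suppose that, for each $t\ge0$, there are $r_1,\dots,r_N$ with
$$r_j-r_{j+1}\ge L_0,\qquad\Big\|u(t)-\sum_jQ^j(\cdot-r_j)\Big\|_{L^\infty}\le\alpha .$$
Then there are $C^1$ functions $c_j(t)$, $\rho_j(t)$ such that, for every $\beta>b(\alpha)$,
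$$u(t)-\sum_jQ_{c_j(t)}^j(\cdot-\rho_j(t))\to0\quad\text{in }(L^2\cap L^\infty)(x>\beta t)\text{ as }t\to+\infty.$$
If $u$ is admissible, the convergence holds in $H^1(x>\beta t)$. Part 2 of Theorem \ref{TH1} holds for each $j$.
\end{theorem}

\noindent\emph{Proof.} (a) Decomposition. The construction in Lemma \ref{mod} and the estimate \eqref{par} only use $u$ on a bounded interval around the soliton. If two ordered sums as above are $3\alpha$-close in $L^\infty$, their centers are close, for $\alpha_0$ and $1/L_0$ small. We can therefore modulate around each soliton separately. This gives $C^1$ functions $c_j$, $\rho_j$ such that $\rho_j-r_j$, $c_j-c_j^0$ and $\rho_j'-c_j^0$ are uniformly small.

We may assume $\beta\le\frac12c_N^0$. Set $\beta_0=+\infty$, $\beta_j=\frac12(c_j^0+c_{j+1}^0)$ for $1\le j<N$, and $\beta_N=\beta$. For some $\delta_0>0$,
$$\beta_j+\delta_0\le\rho_j'\le\beta_{j-1}-\delta_0 .$$
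For large $t$, the interval $[\beta_jt,\beta_{j-1}t]$ is at distance at least $\frac12\delta_0t$ from each $\rho_i(t)$ with $i\ne j$.

\smallskip

(b) Smallness away from the solitons. Define $\sigma$ and $\I$ as in Section 4.1. By Lemma \ref{monu}, inequality \eqref{path} holds for $\sigma\le y'\le2c_1^0$, with one error term for each $\rho_i$. Thus $\I(t,\beta_jt)$ has a limit $\I_j$, for $1\le j\le N$. Set $\I_0=0$. We claim that
\begin{equation}\label{multi}
\begin{split}
\liminf_{t_0\to+\infty}\I(t_0,\rho_j(t_0)-A)&\ge\I_j-Ke^{-\delta A},\\
\limsup_{t_0\to+\infty}\I(t_0,\rho_j(t_0)+A)&\le\I_{j-1}+Ke^{-\delta A}.
\end{split}
\end{equation}
For the first inequality, follow the line of slope $\sigma$ forward from $(t_0,\rho_j(t_0)-A)$ until it meets $x=\beta_jt$. For the second one, when $j\ge2$, follow the line of slope $\sigma$ backward from $(t_0,\rho_j(t_0)+A)$. It meets $x=\beta_{j-1}t$ at the time
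$$t_1=\frac{\rho_j(t_0)+A-\sigma t_0}{\beta_{j-1}-\sigma},$$
which tends to $+\infty$ with $t_0$. Both segments lie in $\beta_jt\le x\le\beta_{j-1}t$ and satisfy $|y-\rho_j|\ge A+\delta_0|t-t_0|$. The error in \eqref{path} is therefore at most $Ke^{-\delta A}+o(1)$ as $t_0\to+\infty$. For $j=1$, the second inequality is proved as \eqref{right}. This establishes \eqref{multi}.

By \eqref{multi}, each of the quantities
$$\I(t,\rho_1+A),\qquad\I(t,\rho_{j+1}+A)-\I(t,\rho_j-A),\qquad\I(t,\beta t)-\I(t,\rho_N-A)$$
has upper limit at most $Ke^{-\delta A}$. Hence \eqref{tail} holds on the set $\{x>\beta t,\ \min_j|x-\rho_j(t)|>A\}$.

\smallskip

(c) Convergence. Apply Step 2 of Section 4.1 around $\rho_j$. The other solitons escape to infinity. By (b), each limit $\tilde u$ satisfies \eqref{tight} with the soliton $Q^j$. Theorem \ref{TH3} then gives $u(t,\cdot+\rho_j(t))-Q_{c_j(t)}^j\to0$ locally uniformly. With (b), this yields the convergence in $L^2\cap L^\infty$. It also gives $c_j'\to0$, $\rho_j'-c_j\to0$ and, taking $d=u^2$,
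$$\int(Q_{c_j(t)}^j)^2\to\I_j-\I_{j-1}.$$
Finally, Step 3 applies with $\mathcal E(c)$ replaced by the sum of the $N$ corresponding terms, and with $\Gamma$ defined from $u-\sum_jQ_{c_j}^j(\cdot-\rho_j)$.\hfill$\Box$

\appendix

\section{Monotonicity results}

Let $\nu=\theta/4$ if \eqref{hol} is assumed, and $\nu=1/4$ otherwise. Fix $\vartheta\in C^\infty(\R)$ such that
$$\vartheta(x)=\tfrac34x\ \text{ for }x\le0,\qquad-\tfrac1{16}\le\vartheta''\le0,\qquad\vartheta'(x)=-\nu\ \text{ for large }x,$$
and let $\psi(x)=\int_{-\infty}^xe^{2\vartheta}$. This function is bounded and increasing, and it equals $\frac23e^{3x/2}$ for $x\le0$. With $x_+=\max(x,0)$, it satisfies
\begin{equation}\label{psi}
\begin{gathered}
|\psi''|+|\psi'''|\le K\psi',\qquad\psi'\le K\psi,\qquad\psi'\le Ke^{-2\nu|x|},\\
\psi\le Ke^{2\nu x_+}\psi',\qquad\psi^2\le Ke^{3x/2}\psi' .
\end{gathered}
\end{equation}
For $\chi(x)=\psi(\kappa(x-y))$, $\kappa>0$, and $w\in H^1$, we have
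\begin{equation}\label{pos}
3\int w_x^2\chi'-\int w^2\chi'''\ge\frac15\int w_x^2\chi'-\frac34\kappa^2\int w^2\chi' .
\end{equation}
By scaling, it suffices to check this for $\kappa=1$ and $y=0$. The left-hand side then equals
$$3\int\big((e^\vartheta w)_x\big)^2+\int\big(\vartheta''-(\vartheta')^2\big)w^2\psi'\ge-\frac58\int w^2\psi' .$$
Since $\psi'''\le\frac94\psi'$, it is also at least $3\int w_x^2\psi'-\frac94\int w^2\psi'$. Averaging the two bounds with weights $\frac{12}{13}$ and $\frac1{13}$ gives \eqref{pos}. The same proof applies to $\chi=e^{3x/2}$, $\kappa=1$ and $w\in X^1$.

Identities and inequalities involving $\frac d{dt}$ are meant in integrated form. We use Kato's identity \cite{Kato} in the following setting. Let $w$ be weakly continuous in time with values in $L^2_{\rm loc}$, and let $w_t+w_{xxx}=G_x+H$, where $w,w_x,G,H$ are locally square integrable in $(t,x)$. If $\chi(t,x)$ is $C^1$ in $t$, and smooth and compactly supported in $x$, then
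\begin{equation}\label{kato}
\frac d{dt}\int w^2\chi=-3\int w_x^2\chi_x+\int w^2(\chi_{xxx}+\chi_t)-2\int G(w\chi)_x+2\int Hw\chi .
\end{equation}
Indeed, this holds after mollification in $x$, and each term passes to the limit. The noncompact weights used below are reached by truncation and dominated convergence.

\subsection{Monotonicity for $u(t)$}

\begin{lemma}\label{monu}
Let $u$ be a solution. Suppose that, for some $b',R_1>0$ and some continuous functions $\rho_1,\dots,\rho_N$,
\begin{equation}\label{far}
2P(u(t,x))\le b'u^2(t,x)\quad\text{whenever }\min_j|x-\rho_j(t)|\ge R_1 .
\end{equation}
Let $\kappa,\Sigma>0$. There are $\lambda,K>0$ such that, for any $C^1$ path with $b'+\frac78\kappa^2\le y'\le\Sigma$, the weight $\chi=\psi(\kappa(x-y(t)))$ satisfies
\begin{equation}\label{mon1}
\frac d{dt}\int u^2\chi+\lambda\int(u_x^2+u^2)\chi_x\le K\sum_j\psi'\big(\kappa(\rho_j-y)\big).
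\end{equation}
If $u$ is admissible, there is $\Lambda$, independent of the path, such that $d=u_x^2-2F(u)+\Lambda u^2$ satisfies $d\ge u_x^2+u^2$ and
\begin{equation}\label{mon2}
\frac d{dt}\int d\,\chi+2\int u_{xx}^2\chi_x\le K\sum_j\psi'\big(\kappa(\rho_j-y)\big).
\end{equation}
\end{lemma}

Under the assumptions of Theorems \ref{TH1}, \ref{TH3} or \ref{TH4}, condition \eqref{far} holds for each $b'>b(\alpha)$ and a suitable $R_1$. This follows from the continuity of $b$ and the decay of the solitons.

\medskip

\noindent\emph{Proof.} Identity \eqref{kato} with $G=-f(u)$ gives
$$\frac d{dt}\int u^2\chi=-3\int u_x^2\chi_x+\int u^2\chi_{xxx}+\int\big(2P(u)-y'u^2\big)\chi_x .$$
By \eqref{pos} and \eqref{far}, the right-hand side is at most
$$-\frac15\int u_x^2\chi_x-\frac{\kappa^2}8\int u^2\chi_x+K\sum_j\int_{|x-\rho_j|<R_1}\chi_x .$$
Since $|\psi''|\le K\psi'$, this proves \eqref{mon1}.

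Now let $u$ be admissible, and first let $\chi$ have compact support in $x$. We apply \eqref{kato} to $w=u_x$ and $G=-f'(u)u_x$. Mollification also gives
$$\frac d{dt}\int F(u)\chi=\int(u_{xx}+f(u))(f(u)\chi)_x+\int F(u)\chi_t .$$
Therefore $e=u_x^2-2F(u)$ satisfies
$$\frac d{dt}\int e\chi=\int\big[-(u_{xx}+f(u))^2-2u_{xx}^2+2f'(u)u_x^2\big]\chi_x+\int u_x^2\chi_{xxx}+\int e\chi_t .$$
Multiply the weight of the lemma by a cutoff which increases from $0$ to $1$ on $[-n-1,-n]$ and decreases to $0$ on $[n,n+1]$. Among the terms containing derivatives of the cutoff, those with $u_{xx}$ are nonpositive on the left, and they tend to $0$ on the right by \eqref{adm}. The others tend to $0$ by dominated convergence. We obtain
\begin{equation}\label{ener}
\frac d{dt}\int e\chi+2\int u_{xx}^2\chi_x\le K\int(u_x^2+u^2)\chi_x .
\end{equation}
Adding a large multiple of \eqref{mon1} gives \eqref{mon2}.\hfill$\Box$

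\medskip

\noindent\emph{Admissibility of limits of regular solutions.} Suppose that, on $[0,T]$, $u$ is the weak limit of solutions $u_j\in L^\infty_tH^2$ which are bounded in $L^\infty_tH^1$, and that $u_j(0)\to u(0)$ in $H^1$. The $u_j$ may solve \eqref{kdv} with nonlinearities $f_j\to f$ in $C^1_{\rm loc}$. Take $\chi=\psi(x-n)$. Estimate \eqref{ener}, whose proof needs no lower bound on $y'$, the mass identity and Gronwall's lemma give
$$\int_0^T\!\!\int(\partial_x^2u_j)^2\psi'(x-n)\le K_T\int\big((\partial_xu_j)^2+u_j^2\big)(0)\,\psi(x-n).$$
Letting $j\to\infty$, and then $n\to+\infty$, we obtain \eqref{adm}. It is enough to have such approximations locally in time.

\subsection{Monotonicity for $\eta(t)$}

\begin{lemma}\label{moneta}
There are $\alpha_0>0$, $R_0\ge1$ and $K_0>0$, depending only on $f$ and $Q$, such that any solution satisfying \eqref{tube} with $\alpha\le\alpha_0$ verifies
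$$\frac d{dt}\int\eta^2\chi+\frac1{10}\int(\eta_x^2+\eta^2)\chi'\le K_0\int_{|x|<R_0}\eta^2$$
in each of the following cases:
\begin{itemize}
\item[\rm(i)] $\chi=e^{3x/2}$, and $\eta\in L^\infty(I,X^0)\cap L^2_{\rm loc}(I,X^1)$;
\item[\rm(ii)] $\chi=e^{3\kappa y/2}\psi(\kappa(x-y))$ with $y\ge0$ and $\kappa\in\{\frac12,1\}$, and \eqref{hol} holds.
\end{itemize}
\end{lemma}

\noindent\emph{Proof.} Write
$$f(Q_c+\eta)-f(Q_c)=f(\eta)+U\eta,\qquad U=\int_0^1\big(f'(Q_c+s\eta)-f'(s\eta)\big)ds,$$
and let $H=\ell_1Q_c'+\ell_2S_c$. By \eqref{eqeta} and \eqref{kato},
$$\frac d{dt}\int\eta^2\chi=-3\int\eta_x^2\chi'+\int\eta^2\chi'''+\int\big(2P(\eta)-\rho'\eta^2\big)\chi'+2\int U\eta(\eta\chi)_x+2\int H\eta\chi .$$
We have $|\rho'-1|+\|\eta\|_{L^\infty}\le K\alpha$. By \eqref{pos}, for small $\alpha_0$, the sum of the first three terms is at most $-\frac15\int(\eta_x^2+\eta^2)\chi'$.

For the fourth term, note that
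$$|U\eta(\eta\chi)_x|\le|U|\big(1+\chi/\chi'\big)(\eta_x^2+\eta^2)\chi' .$$
The factor $|U|(1+\chi/\chi')$ tends to $0$ as $|x|\to\infty$, uniformly in $u$, $t$ and $y$. In case (i), this follows from the local uniform continuity of $f'$, since $\chi/\chi'$ is constant. In case (ii), it follows from $|U|\le K|Q_c|^\theta\le Ke^{-3\theta|x|/4}$ for large $|x|$, and $\chi/\chi'\le Ke^{\theta x_+/2}$. We fix $R_0\ge1$ so that this factor is at most $\frac1{60}$ for $|x|\ge R_0$. On $[-R_0,R_0]$, both $\chi$ and $\chi'$ lie between positive constants independent of $y$. Using Young's inequality on this interval, we get
$$2\Big|\int U\eta(\eta\chi)_x\Big|\le\frac1{30}\int(\eta_x^2+\eta^2)\chi'+K\int_{|x|<R_0}\eta^2 .$$

Finally, \eqref{psi} gives $\chi^2/\chi'\le Ke^{3|x|/2}$, uniformly in $y$. By Claim \ref{lin} and \eqref{par},
$$2\Big|\int H\eta\chi\Big|\le\frac1{30}\int\eta^2\chi'+K\|H\|_{X^0}^2\le\frac1{30}\int\eta^2\chi'+K\int_{|x|<1}\eta^2 .$$
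Since $\frac15-\frac2{30}\ge\frac1{10}$, the lemma follows.\hfill$\Box$

\end{document}
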